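# Bottleneck Inequalities with Bi-Ricci Curvature.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that closed Riemannian manifolds with *positive bi-Ricci curvature* have *virtually free* fundamental groups, in all dimensions, and that every finitely generated virtually free group occurs. This follows from a metric inequality: in the universal covering, no path with the same endpoints as a minimizing segment can stay far from a point of that segment.

The proof, like the argument behind Gromov's band width inequalities, uses descent to a minimal hypersurface. We introduce a warped extra direction before the hypersurface, and this yields a Jacobi field which is bounded from below.

## 1. Formulation of the Main Inequality.

All manifolds are connected and of dimension $n\ge 3$. The *bi-Ricci curvature* [ShY 1996] of an orthonormal pair $e,\nu$ is
$$biRic(e,\nu)=Ric(e,e)+Ric(\nu,\nu)-\kappa(e\wedge\nu),$$
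where $\kappa$ is the sectional curvature. For $n=3$ it equals $\frac12 Sc$. It is positive on $S^{n-1}\times\mathbb R$, and it vanishes on the flat planes of $S^{n-2}\times \mathbb R^2$.

A manifold has *bounded geometry* if it is complete, its injectivity radius is at least some $\iota>0$, and $|\nabla^k Rm|\le C_k$ for all $k\geq 0$. Coverings of closed manifolds have this property.

**[⋈] Bottleneck Inequality.** *Let $X$ be a simply connected $n$-manifold of bounded geometry with $biRic\ge\delta>0$. There is a constant $D=D(n,\delta,\iota,\{C_k\})$ such that*
$$dist(o,P)\le D$$
*for every minimizing segment $\sigma$, every point $o\in\sigma$ and every path $P$ joining the endpoints of $\sigma$.*

**Virtual Freeness Theorem.** *A group is the fundamental group of a closed Riemannian manifold with $biRic>0$ if and only if it is finitely generated and has a free subgroup of finite index.*

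The "only if" part holds in every dimension. In the "if" part the dimension of our manifold depends on the group.

**Corollaries.** *Let $M$ be a closed $n$-manifold with $biRic>0$, and let $\tilde M$ be its universal covering.*

(a) *$\tilde M$ admits a continuous map to a graph with all fibres of diameter at most $6D+4$. Thus its macroscopic dimension is at most one.*

(b) *If $\pi_1(M)$ is infinite, then $H_{n-1}(\tilde M;\mathbb Z)\ne0$.*

For example, no product $B\times N$ of closed manifolds, with $B$ aspherical and $\dim B\ge2$, has $biRic>0$. No cohomology classes of degree one are needed for this, on $B$ or on its finite coverings.

**On Bounded Geometry.** This assumption cannot be dropped from [⋈]. Xu [Xu 2025] found examples in all dimensions $n\geq6$, and here is one of the same kind for $n\ge7$.

Let $f$ be a positive radial solution of $\Delta f=-f/4$ on the hyperbolic plane. It is bounded, as are $|\nabla f|/f$ and $|\nabla^2f|/f$. Give $H^2\times S^{n-2}$ the metric $g_{H^2}+\varepsilon^2f^2g_{S^{n-2}}$. The horizontal planes have
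$$biRic=-1-(n-2)\frac{\Delta f}{f}=\frac{n-6}4,$$
and for small $\varepsilon$ the curvature of the fibres makes $biRic$ uniformly positive on all planes. Yet this manifold is quasi-isometric to $H^2$.

### 1.1. On Earlier Work, the Method and the Facts Used.

**1. What was known.** Shen and Ye [ShY 1996] bounded the size of stable minimal hypersurfaces under $biRic\geq\delta$ for $n\le5$. In these dimensions Xu [Xu 2025] and Ma [Ma 2024] bounded the Urysohn 1-width by means of $\mu$-bubbles, and Ma deduced virtual freeness. The passage from a metric bound of this type to virtual freeness goes back to Ramachandran and Wolfson [RW 2010].

For $n\ge6$ I know only of partial results.

- Brendle, Hirsch and Johne [BHJ 2024] exclude $biRic>0$ on $\mathbb T^2\times N$ for $n\le7$, using closed minimal hypersurfaces.
- Mazurowski, Wang and Yao [MWY 2025] formulate a conjecture on $m$-intermediate curvature, whose case $m=2$ is the statement of Corollary (b). They prove it for $n\le5$, and for most $m$ when $n=6$.
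- Sweeney [Sw 2026] studies tame contractible manifolds with $biRic>0$ and a lower Ricci bound for $n=6,7$.

For the similar looking condition of two-positive Ricci curvature, virtual freeness is false [CZ 2026].

**2. Why the dimension mattered.** On a bubble of mean curvature $H$, the Gauss equation leaves the term $|A|^2-|Ae|^2+H\langle Ae,e\rangle$. Its sharp lower bound is $\frac{6-n}{4}H^2$, which is of no use for large $n$. This suggests working with $H=0$. But minimal hypersurfaces in $\tilde M$ need not be compact, and their Jacobi fields may decay exponentially, in which case stability yields no contradiction.

**3. The method and related arguments.** In [Gr 2018, §2] Gromov passes to a minimal hypersurface $Y$ and then to a warped product $(Y\times\mathbb T^1,\,dy^2+\phi^2dt^2)$, where $\phi$ is the lowest eigenfunction of the second variation. In §§11.6 and 11.7 of that paper he controls minimizers in open manifolds by local geometry bounds and by prescribing a boundary of codimension two. We also descend to a minimal hypersurface, and the rest of our construction loosely resembles his.

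We first form a warped product $X\times\mathbb R$, twisted along a set of codimension two. Then we take a minimal graph in it, whose Jacobi field is supplied by the symmetry (section 3). At its steepest point this field is essentially smallest, so a limit taken there has a Jacobi field *bounded from below* (section 4). A Bochner argument shows that such a limit has finite volume (section 5).

The degeneration of graphs to cylinders is familiar from the work of Schoen and Yau on Jang's equation [SY 1981]. Section 5 is a version, for singular hypersurfaces, of the finite volume arguments of Bakry [Bak 1986] and X.-M. Li [Li 1995]. Compare also [AX 2024].

**4. Standard facts.** Besides Cheeger–Gromov compactness and linear elliptic theory, we use the following.

**(M)** [Giu 1984], [Sim 1983, §§34–37]. Let $E_j$ be perimeter minimizing sets for smoothly converging metrics in dimension $n+1$. A subsequence converges in $L^1_{loc}$ to a minimizing set $E$, and the boundaries converge to $N=\partial E$ as sets and as measures. Their areas in small $r$-balls are at most $Cr^n$. The singular set of $N$ is closed, of dimension at most $n-7$, and empty if $n<7$. Near regular points the convergence is smooth, with multiplicity one. A point $p\in N$ is regular if $E$ or its complement contains a smooth domain with $p$ on its boundary.

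**(V)** [Sim 1983, §17]. If $v\ge0$ satisfies $\Delta v\ge-Cv$ on a minimal submanifold $N$ which is proper in a small ball $B(p,r_0)$, $p\in N$, then $v(p)\le C'\int_{N\cap B(p,r_0)}v$. The constants depend only on $C$, $r_0$ and the ambient geometry. This is the monotonicity formula.

**(E)** [LU 1968, Ch. 4]. Let $a(x,\xi)$ be smooth, with $a_\xi$ bounded and uniformly positive, and with $|a|+|a_x|\le C(1+|\xi|)$. Then $H^1$-solutions of $\operatorname{div}a(x,dG)=0$ are smooth. They satisfy interior $C^{1,\gamma}$-estimates in terms of these bounds and of $\|dG\|_{L^2}$.

## 2. From Lines to Bottlenecks and to Fundamental Groups.

Fix $n,\iota,\{C_k\}$. Let $\mathcal X$ be the class of oriented $n$-manifolds of bounded geometry with these constants such that
$$\text{every compactly supported closed 1-form is exact.}\tag{$*$}$$

The class $\mathcal X$ is compact under pointed smooth convergence. Indeed, orientations pass to limits. A compactly supported closed form and a loop in a limit can be transplanted to the approximating manifolds, so $(*)$ passes to limits as well. So does the inequality $biRic\ge\delta$.

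A *line* is a unit speed geodesic $\ell:\mathbb R\to X$ which minimizes between any two of its points.

**Line Theorem.** *If $X\in\mathcal X$ has $biRic\ge\delta>0$, then the two rays of every line in $X$ go to different ends of $X$.*

This is proved in sections 3–5. We first derive its consequences.

*Proof of* [⋈]. Suppose there are $X_j,\sigma_j,o_j,P_j$ with $dist(o_j,P_j)\ge j$. A subsequence of $(X_j,o_j,\sigma_j)$ converges to $(X,o,\ell)$, where $X\in\mathcal X$ and $\ell$ is a line. By the Line Theorem there is a smooth function $F$ on $X$ such that $dF$ has compact support and $\int_\ell dF=1$.

Transplant $dF$ to a closed form on $X_j$, supported in a ball of fixed radius around $o_j$. For large $j$ this form vanishes along $P_j$ and has integral $1$ along $\sigma_j$. This is impossible, since $X_j$ is simply connected. QED.

*Proof of the "only if" part.* A geodesic metric space with the property [⋈] is quasi-isometric to a tree [Man 2005, Theorem 4.6]. A finitely generated group which is quasi-isometric to a tree is virtually free (see [Ant 2011]). Apply this to $\tilde M$ and $\pi_1(M)$. QED.

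*Proof of the Corollaries.* (a) Let $r$ be the distance to a base point, and cover $\tilde M$ by the components of the sets $\{k-1<r<k+1\}$, $k=0,1,2,\dots$. The nerve of this covering is a graph, so it suffices to bound the diameters of the components.

Let $x,y$ lie in one component, and let $o$ be the midpoint of a minimizing segment between them. Applying [⋈] to a path inside the component gives $r(o)\ge k-1-D$. Applying it to the two minimizing segments from $x$ and $y$ to the base point gives a point $q$ on one of them, say on that from $x$, with $dist(q,o)\le D$. Then $dist(q,x)=r(x)-r(q)\le2+2D$, and hence $dist(x,y)=2\,dist(x,o)\le4+6D$.

(b) If $\pi_1(M)$ is infinite, then $\tilde M$ contains a line, so it has at least two ends. A closed hypersurface separating two ends is not homologous to zero. QED.

## 3. Steep Minimal Graphs in Warped Products.

No positivity of curvature is used in this section or the next. Throughout both, $(X,g)\in\mathcal X$ contains a line $\ell$ whose two rays go to *the same* end. Thus
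$$\int_\ell dF=0\quad\text{whenever $dF$ has compact support.}\tag{1}$$
Constants written $C_k'$ depend only on $k$ and on $\mathcal X$.

**Steep Graph Lemma.** *For each integer $j\geq1$ there are smooth functions $\phi>0$ and $F$, a smooth 1-form $\alpha$ and a point $x_j\in X$ with the following properties, where*
$$\omega=dF+\alpha,\qquad W=\sqrt{1+\phi^2|\omega|^2},\qquad Z=\phi^2\omega^\sharp/W.$$

(i) *$|\nabla^k\log\phi|\le C_k'/j$ for all $k\ge1$.*

(ii) *Either $\alpha$ is exact on the ball $B(x_j,j)$, or $\phi(x_j)|\nabla^k\alpha|\le C_k'/j$ for all $k\ge0$.*

(iii) *The $(n-1)$-form $i_Z\,vol_g$ is exact on $X$.*

(iv) *The maximum of $\phi|\omega|$ on $X$ equals $j$ and is attained at $x_j$.*

*Proof.* **Step 1. The warping and the twisting.** By bounded geometry and a partition of unity, every 1-Lipschitz function $h$ has a smooth approximation $\tilde h$ with $|\tilde h-h|\le1$ and $|\nabla^k\tilde h|\le C_k'$ for $k\ge1$.

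Let $b$ be the Busemann function with $b(\ell(t))=t$, and let $r=dist(\ell(0),\cdot)$. For a number $R>4$ put
$$d=\max(|b|,\,|r-R|).$$
Fix a smooth $\psi:\mathbb R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and define
$$f=\psi(\tilde b),\qquad\chi=1-\psi(\tilde r-R),\qquad\alpha_1=\frac1j\,\chi\,df,\qquad\phi=e^{\tilde d/j}.$$
Then (i) holds, $\alpha_1$ has compact support, and $\int_\ell\alpha_1=1/j$.

Condition (ii) holds for each of the forms $s\alpha_1$, $0\le s\le1$, and for *every* point $x$ in the role of $x_j$. Indeed, $df$ is supported in $\{|b|\le2\}$ and $d\chi$ in $\{|r-R|\le2\}$. If $d(x)>j+2$, then $f$ or $\chi$ is constant on $B(x,j)$, so $\alpha_1$ is exact there. If $d(x)\le j+2$, then $\phi(x)\le e^4$.

Since $d(\ell(t))\ge\max(|t|,R/2)$, we have $\int_\ell\phi^{-1}\le e(R+2j)e^{-R/2j}$. Fix $R$ so large that
$$j\int_\ell\phi^{-1}<\frac1j.\tag{2}$$

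**Step 2. A variational problem.** Choose a smooth radial function $\Phi(\xi)$, with bounded and uniformly positive Hessian, such that
$$\Phi(\xi)=\sqrt{1+|\xi|^2}-1\quad\text{for }|\xi|\le j.$$
Consider the Hilbert space of 1-forms with the norm $\|\phi\omega\|_{L^2}$. Let $\mathcal H$ be the closure in it of the compactly supported differentials of smooth functions. The functions themselves need not have compact support. By the Poincaré inequality, every element of $\mathcal H$ is the differential of a function in $H^1_{loc}$.

For $s\in[0,1]$, let $\omega_s=dF_s+s\alpha_1$ be the unique minimizer of $\int_X\Phi(\phi\omega)$ on $s\alpha_1+\mathcal H$, and put $\xi_s=\phi\omega_s$. Then $\xi_0=0$ and
$$\int_X\langle\nabla\Phi(\xi_s),\phi\eta\rangle=0\quad\text{for all }\eta\in\mathcal H.\tag{3}$$
Subtract the equations for $s$ and $s'$, and test with $\eta=dF_s-dF_{s'}$. Uniform convexity gives $\|\xi_s-\xi_{s'}\|_{L^2}\le C|s-s'|$.

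On a ball of fixed small radius around $x$, the function $G=\phi(x)F_s$ solves
$$\operatorname{div}\Big(\hat\phi\,\nabla\Phi\big(\hat\phi\,(dG+s\phi(x)\alpha_1)\big)\Big)=0,\qquad\hat\phi=\phi/\phi(x).$$
For fixed $j$, this equation satisfies the hypotheses of (E) uniformly in $x$ and $s$. Hence $F_s$ is smooth, and the forms $\xi_s$ are uniformly Hölder continuous. Together with the $L^2$-bounds, this shows that $\xi_s$ tends to zero at infinity and that $\max_X|\xi_s|$ is continuous in $s$.

**Step 3. The inequality $\max|\xi_1|>j$.** Fix $\rho<\iota/3$. For $dF\in\mathcal H$ and $i\in\mathbb Z$, let $m_i(F)$ be the mean of $F$ over $B(\ell(i\rho),\rho)$. The Poincaré inequality on $B(\ell(i\rho),2\rho)$ gives
$$|m_{i+1}(F)-m_i(F)|\le C\,\phi(\ell(i\rho))^{-1}\|\phi\,dF\|_{L^2}.$$
The numbers $\phi(\ell(i\rho))^{-1}$ are summable. So $J(dF)=\sum_i(m_{i+1}(F)-m_i(F))$ is a bounded linear functional on $\mathcal H$. By (1) it vanishes on a dense subspace, and hence on all of $\mathcal H$.

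Suppose that $|\xi_1|\le j$ everywhere. Then $|dF_1|\le j/\phi$ outside a compact set, so $m_i(F_1)-F_1(\ell(i\rho))\to0$ as $|i|\to\infty$. Therefore $\int_\ell dF_1=J(dF_1)=0$, and
$$\frac1j=\int_\ell\alpha_1=\int_\ell\omega_1\le j\int_\ell\phi^{-1},$$
contrary to (2).

**Step 4.** By continuity there is an $s$ with $\max|\xi_s|=j$. Take $F=F_s$ and $\alpha=s\alpha_1$, and let $x_j$ be a point where the maximum is attained. This gives (iv).

Since $|\xi_s|\le j$, we have $\phi\nabla\Phi(\xi_s)=Z$. By (3) and $(*)$, the form $i_Zvol_g$ is closed and pairs to zero with every compactly supported closed 1-form. By Poincaré duality it is exact. QED.

## 4. Vertical Limits of Graphs and Their Jacobi Fields.

Put $m=n-1$. A *wall* in a manifold of the class $\mathcal X$ is a connected, smooth, embedded, two-sided minimal hypersurface $\Sigma$ such that

- its volume in small ambient $r$-balls is at most $Cr^m$;
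- the closed set $S=\bar\Sigma\setminus\Sigma$ has dimension at most $m-7$, and is empty if $m<7$.

Any compact part of $S$ can be covered by finitely many small balls $B(y_i,r_i)$ with
$$\sum_ir_i^{m-4}\ \text{ arbitrarily small.}\tag{4}$$
Let $\eta_i$ vanish on $B(y_i,r_i)$, equal $1$ outside $B(y_i,2r_i)$ and have gradient at most $1/r_i$. Put $\eta_S=\min_i\eta_i$. Then $\int_\Sigma|\nabla\eta_S|\le C\sum r_i^{m-1}$ is small. Hence Stokes' formula and the first variation formula hold on $\Sigma$, for compactly supported ambient forms and vector fields, with no contribution from $S$.

In particular (V) applies with $v=1$, so balls of a fixed radius centred on $\Sigma$ contain a definite volume of $\Sigma$. Thus *unbounded walls have infinite volume.*

We write $\nu$ for the unit normal of a wall, $A$ for its shape operator, and
$$V=|A|^2+Ric(\nu,\nu).$$

**Wall Theorem.** *Suppose that $X\in\mathcal X$ contains a line whose rays go to the same end. Then some pointed limit $X_\infty$ of $X$ contains an unbounded wall $\Sigma$ such that $\Sigma\times\mathbb R$ carries a smooth function $u$ with*
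$$\Delta_\Sigma u+\partial_z^2u+Vu=0,\qquad u\ge1.\tag{5}$$

*Proof.* Apply the Steep Graph Lemma for each $j$. Pass to a subsequence such that $(X,x_j)$ converges to $(X_\infty,x_\infty)$. Compact subsets of $X_\infty$ are regarded as subsets of $B(x_j,j)$ for large $j$.

**Step 1. The graphs.** On $B(x_j,j)$ put $\hat\phi=\phi/\phi(x_j)$ and $\hat\omega=\phi(x_j)\omega$. Write
$$\hat\omega=d\hat F+\hat\alpha,\qquad\hat F(x_j)=0,$$
with $\hat\alpha=0$ in the first case of (ii) and $\hat\alpha=\phi(x_j)\alpha$ in the second. By (i) and (ii), the metrics
$$\bar g_j=g+\hat\phi^2(dz+\hat\alpha)^2\quad\text{on }B(x_j,j)\times\mathbb R$$
converge smoothly on compact sets to the product metric on $X_\infty\times\mathbb R$.

The graph $N_j=\{z=\hat F\}$ passes through $p_j=(x_j,0)$ and has area element $W\,vol_g$. It is minimal, because $\operatorname{div}Z=0$. Its vertical translates form a minimal foliation, whose unit normal $\nu_j$ is dual to
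$$\frac{\hat\phi\,(dz+\hat\alpha)-\hat\phi\,\hat\omega}{W}.$$
Hence $\Omega_j=i_{\nu_j}vol_{\bar g_j}$ is a closed $z$-invariant calibration, and the subgraph $E_j=\{z<\hat F\}$ minimizes perimeter. With the orientation $dz\wedge vol_g$, the formula for $\nu_j$ also gives
$$i_{\partial_z}\Omega_j=\phi(x_j)^{-1}\,i_Zvol_g.\tag{6}$$

Since $\partial_z$ is a Killing field, the function
$$u_j=\sqrt{1+j^2}\;\bar g_j(\partial_z,\nu_j)=\frac{\sqrt{1+j^2}}{W}\,\hat\phi$$
solves the Jacobi equation on $N_j$. By (iv),
$$u_j\ge\hat\phi,\qquad u_j(p_j)=1,\tag{7}$$
and $\hat\phi\to1$ on compact sets.

By (M) we may assume that the sets $E_j$ converge to a minimizing set $E\subset X_\infty\times\mathbb R$. Let $N=\partial E$.

**Step 2. The Jacobi fields converge on one component.** The point $(x_\infty,0)$ may be singular, so we look for a regular point at which the $u_j$ stay bounded.

On a fixed small ball $B$ around $p_j$, the function $v_j=1/u_j$ is at most $2$ and satisfies
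$$\Delta v_j\ge\big(|A_{N_j}|^2+Ric_{\bar g_j}(\nu_j,\nu_j)\big)v_j\ge-Cv_j.$$
By (V) and (7), $\int_{N_j\cap B}v_j\ge1/C'$. The area of $N_j\cap B$ is bounded. So there is $c>0$, independent of $j$, such that $v_j\ge c$ on a subset of $N_j\cap B$ of area at least $c$.

The singular set of $N$ has zero area, and the area measures converge. Hence this set has a neighbourhood in which $N_j\cap B$ has area less than $c$ for all large $j$. After passing to a subsequence, we obtain points $q_j\in N_j$ with $u_j(q_j)\le1/c$ which converge to a regular point $q\in N$.

Let $N^0$ be the component of the regular part of $N$ which contains $q$. By the Harnack inequality and interior estimates, a subsequence of the $u_j$ converges smoothly on compact subsets of $N^0$ to a Jacobi field $u$. By (7), $u\ge1$. Moreover,
$$\bar g_j(\partial_z,\nu_j)=u_j/\sqrt{1+j^2}\to0$$
on these subsets, so $\partial_z$ is tangent to $N^0$.

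**Step 3. $N^0$ is a cylinder.** Let $(x,z_0)\in N^0$. In a small box $B'\times(z_0-\epsilon,z_0+\epsilon)$ around this point, $E$ coincides with $B^-\times(z_0-\epsilon,z_0+\epsilon)$. Here $B^-$ and $B^+$ are the two sides of a smooth hypersurface through $x$ in $B'$. Since $E$ is a limit of subgraphs, up to null sets
$$B^-\times(-\infty,z_0)\subset E,\qquad \big(B^+\times(z_0,\infty)\big)\cap E=\emptyset.$$
By the last assertion of (M), every point of $N$ on the line $\{x\}\times\mathbb R$ is regular. So the intersection of this line with $N^0$ is closed. It is also open, since $\partial_z$ is tangent to $N^0$.

Thus $N^0=\Sigma\times\mathbb R$, where $\Sigma$ is a connected two-sided minimal hypersurface in $X_\infty$. The set $(\bar\Sigma\setminus\Sigma)\times\mathbb R$ lies in the singular set of $N$. The dimension and area bounds in (M) therefore show that $\Sigma$ is a wall. The Jacobi equation on $\Sigma\times\mathbb R$ is (5).

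**Step 4. $\Sigma$ is unbounded.** Suppose that $\bar\Sigma$ is compact. By (6), (iii) and Stokes' formula on $\Sigma$,
$$\int_{\Sigma\times[0,1]}\Omega_j=\pm\,\phi(x_j)^{-1}\int_\Sigma i_Zvol_g=0\tag{8}$$
for all large $j$.

On the other hand, take a smooth compactly supported $\zeta\geq0$ which equals $1$ on $\bar\Sigma\times[0,1]$. The forms $\Omega_j$ are closed and bounded, so
$$\int_N\zeta\,\Omega_j-\int_{N_j}\zeta\,\Omega_j=\int_Ed\zeta\wedge\Omega_j-\int_{E_j}d\zeta\wedge\Omega_j\to0.$$
On $N_j$ the form $\Omega_j$ is the area form. By the convergence of area measures, $\int_N\zeta\,\Omega_j\to\int_N\zeta\,d\,area$.

The density of $\Omega_j|_N$ with respect to area is at most $1+o(1)$ on the support of $\zeta$. Hence it tends to $1$ in $L^1(\zeta\,d\,area)$. It follows that the left side of (8) tends to $vol(\Sigma)>0$, a contradiction. QED.

## 5. Bound on the Volume of Walls and Proof of the Line Theorem.

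**Finite Volume Lemma.** *Let $\Sigma$ be a wall in a manifold of the class $\mathcal X$ with $biRic\ge\delta>0$. If $\Sigma$ carries a smooth function $U$ with*
$$\Delta U+VU\le\frac\delta2\,U,\qquad U\ge1,\tag{9}$$
*then $\Sigma$ has finite volume.*

*Proof.* By the Gauss equation, every unit vector $e$ tangent to $\Sigma$ satisfies
$$Ric_\Sigma(e,e)+V=biRic(e,\nu)+|A|^2-|Ae|^2\ge\delta.\tag{10}$$
Multiplying (9) by $\psi^2/U$ and integrating by parts gives
$$\int_\Sigma\big(|\nabla\psi|^2-V\psi^2\big)\ge-\frac\delta2\int_\Sigma\psi^2\tag{11}$$
for all Lipschitz functions $\psi$ with compact support in $\Sigma$.

Let $f\ge0$ be a smooth compactly supported function on the ambient manifold with $|df|\le1$. For $\lambda>0$, let $w=w_\lambda\in H_0^1(\Sigma)$ solve
$$\lambda w-\Delta w=\lambda f.$$
This $w$ is smooth, and
$$0\le w\le\max f,\qquad\|w\|_{L^2}\le\|f\|_{L^2},\qquad\|dw\|_{L^2}^2\le\lambda\|f\|_{L^2}^2.\tag{12}$$

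**Step 1. Cut-offs.** Test the equation with $\zeta^2w$, where $\zeta$ is an ambient cut-off function between the radii $2r$ and $4r$. Since $w$ is bounded, the volume bound for walls gives
$$\int_{\Sigma\cap B(y,2r)}|dw|^2\le Cr^{m-2}$$
for small $r$, where $C$ may depend on $f$ and $\lambda$. Consequently the functions $\eta_S$ of section 4 satisfy
$$\int_\Sigma|\nabla\eta_S|^2|dw|^2\le C\sum_ir_i^{m-4},$$
which is arbitrarily small by (4).

We multiply $\eta_S$ by ambient cut-offs at infinity with small gradients and use $dw\in L^2$. This gives Lipschitz functions $\eta_k$, compactly supported in $\Sigma$, with
$$\eta_k\to1\ \text{ pointwise},\qquad\int_\Sigma|\nabla\eta_k|^2|dw|^2\to0.\tag{13}$$

**Step 2. The gradient bound.** We claim that
$$|dw|\le\frac{2\lambda}\delta\,U.\tag{14}$$
Where $dw\ne0$, Bochner's formula, Kato's inequality and (10) give
$$\Delta|dw|\ge(\lambda+\delta-V)|dw|-\lambda|df|\ge(\delta-V)|dw|-\lambda.$$
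By (9), the function $U_\lambda=\frac{2\lambda}\delta U$ satisfies
$$\Delta U_\lambda\le(\delta-V)U_\lambda-\lambda U\le(\delta-V)U_\lambda-\lambda.$$
So $p=\max(|dw|-U_\lambda,0)$ satisfies $\Delta p\ge(\delta-V)p$ on the set where it is positive. Multiply by $\eta_k^2p$ and integrate:
$$\int_\Sigma\Big(|\nabla(\eta_kp)|^2+(\delta-V)\eta_k^2p^2\Big)\le\int_\Sigma|\nabla\eta_k|^2p^2.$$
By (11), the left side is at least $\frac\delta2\int\eta_k^2p^2$. By (13), the right side tends to zero. Hence $p=0$, which is (14).

**Step 3.** Fix a smooth function $\theta\ge0$ with compact support in $\Sigma$ and $\int\theta=1$. The equation for $w$ and (14) give
$$\int_\Sigma\theta\,(f-w_\lambda)=\frac1\lambda\int_\Sigma\langle d\theta,dw_\lambda\rangle\le\frac2\delta\int_\Sigma|d\theta|\,U.$$
By (12), every weak $L^2$-limit of $w_\lambda$ as $\lambda\to0$ has zero differential, so it is a constant in $L^2(\Sigma)$. If $\Sigma$ has infinite volume, this constant is zero. Then
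$$\int_\Sigma\theta f\le\frac2\delta\int_\Sigma|d\theta|\,U.$$
The right side is finite and does not depend on $f$. But the ambient manifold is complete, so $f$ can be chosen as large as we wish on the support of $\theta$. This contradiction proves the lemma. QED.

*Proof of the Line Theorem.* Suppose that the two rays of some line go to the same end. The Wall Theorem gives a wall $\Sigma$ of infinite volume, in a manifold with $biRic\geq\delta$, and a solution $u$ of (5).

We remove the extra direction by integrating over it. Put $k=\sqrt{\delta/2}$ and $T=\pi/2k$, and define
$$U(x)=\frac k2\int_{-T}^Tu(x,z)\cos kz\,dz.$$
Then $U\ge1$, and two integrations by parts in $z$ give
$$\Delta U+VU=k^2U-\frac{k^2}2\big(u(x,T)+u(x,-T)\big)\le\frac\delta2\,U.$$
This contradicts the Finite Volume Lemma. QED.

*Remark on Singularities.* The graphs $N_j$ are smooth in every dimension. The singular set of the limit enters only through (M) and (4). No generic regularity theorem is used.

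## 6. Manifolds with Prescribed Virtually Free Fundamental Groups.

It remains to prove the "if" part of the Virtual Freeness Theorem. That connected sums preserve $biRic>0$ is due to Shen and Ye [ShY 1997]. We need an equivariant version for round spheres.

**Necks.** Consider a metric $dt^2+h(t)^2g_{S^{n-1}}$ with $h'^2=1-y(h)$ and $h''=-y'(h)/2$. Its radial and tangential sectional curvatures are $a=y'/2h$ and $b=y/h^2$. All its bi-Ricci curvatures are convex combinations of
$$(n-1)a+(n-2)b\quad\text{and}\quad2a+(2n-5)b.$$
Both numbers are positive if $y>0$ and $(hy)'>0$, since then $a>-b/2$.

The unit sphere has $y=h^2$. Given a small $h_1>0$, let $\eta\geq0$ be a smooth function which equals $1$ near $0$ and vanishes for $h\geq h_1$. Put
$$y=h^2+c\,\eta(h)\,h^{-1/2}.$$
For small $c>0$ we have $(hy)'>0$, and the largest root $h_0<h_1$ of $y=1$ is simple. The solution $h(t)$ with minimum $h_0$ is smooth and even. It gives an $O(n)$-invariant neck with $biRic>0$, which joins two unit spheres and changes them only in arbitrarily small balls.

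**Trees of Spheres.** Let $\Gamma$ be finitely generated and virtually free. It acts on a locally finite tree with finite stabilizers and finite quotient [KPS 1973]. After barycentric subdivision, each edge joins vertices of two different types, and $\Gamma$ preserves the types.

Let $\rho:\Gamma\to Q$ be the quotient by a free normal subgroup of finite index. It is injective on the vertex stabilizers. Let $Q$ act on the unit sphere $S^n$ of the sum of four copies of its real regular representation. Every subgroup of $Q$ is the exact stabilizer of points in infinitely many orbits.

So we can assign to each edge $e$ a point $p_e\in S^n$ with stabilizer $\rho(\Gamma_e)$, such that $p_{\gamma e}=\rho(\gamma)p_e$ and different $\Gamma$-orbits of edges go to different $Q$-orbits.

Distinct edges at a vertex $v$ receive distinct points. Indeed, suppose that $e$ and $\gamma e$ both contain $v$ and that $p_{\gamma e}=p_e$. Then $\gamma v=v$ and $\rho(\gamma)\in\rho(\Gamma_e)$, so $\gamma\in\Gamma_e$.

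Take one copy of $S^n$ for each vertex. For each edge $e$, join the two corresponding copies by a small neck at $p_e$. The result $Y$ is simply connected and has $biRic\ge\delta>0$. The group $\Gamma$ acts on $Y$ properly, cocompactly and isometrically, and the point stabilizers lie in vertex stabilizers.

**Making the Action Free.** Embed $Q$ in some $K=SU(N)$, and give $K$ a bi-invariant metric scaled by $\varepsilon^2$. Let $\Gamma$ act on $K$ by left translations through $\rho$. The diagonal action on $Y\times K$ is free, so the quotient is a closed manifold with fundamental group $\Gamma$.

Let $(a_1,b_1),(a_2,b_2)$ be orthonormal vectors tangent to $Y\times K$, and put $\tau=|b_1|^2+|b_2|^2$. The Gram matrix of $a_1,a_2$ is within $\tau$ of the identity, so $Y$ contributes at least $\delta-C\tau$ to the bi-Ricci curvature.

Since $K$ has non-negative sectional curvature, the curvature term of the pair $b_1,b_2$ is at most each of the numbers $Ric(b_i,b_i)$. So $K$ contributes at least
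$$\tfrac12\big(Ric(b_1,b_1)+Ric(b_2,b_2)\big)\ge c'\varepsilon^{-2}\tau,\qquad c'>0.$$
For small $\varepsilon$ the sum of the two contributions is at least $\delta$. QED.

## 7. Two Questions.

**A.** Our constant $D$ comes from compactness arguments. Can it be bounded explicitly, using only $n$, $\delta$, a lower Ricci curvature bound and a lower bound on the volumes of unit balls?

**B.** What is the least dimension of a closed manifold with $biRic>0$ and a given virtually free fundamental group?
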